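\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Zh}{\Z[\tfrac12]}
\newcommand{\conj}[2]{{}^{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{conjecture}{Conjecture}

\begin{document}

\title{Embedding free soluble groups in finitely presented soluble groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20F16 (20F05 20E22)}
\keywords{Soluble groups, finite presentations, wreath products,
embedding theorems}

\begin{abstract}
The free soluble group of rank $r$ and derived length $k$ lies in a
$k$--fold iterated wreath product of copies of $\Z^r$. We show that this
wreath product embeds in a finitely presented soluble group of derived
length at most $3k$. Consequently every finitely generated soluble group is
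a quotient of a subgroup of a finitely presented soluble group, and the
Fitting length of finitely presented soluble groups is unbounded, even up
to finite index. Our result complements the embedding theorems of Baumslag
and Remeslennikov for metabelian groups and of Thomson for soluble linear
groups, which cover the free soluble groups only for $k\leq 2$.
\end{abstract}

\maketitle

\subsection{Introduction}

The wreath product $\Z^r\wr H$ is the semidirect product of a group $H$
with the free $\Z H$--module of rank $r$. Fixing $r$ and iterating gives
soluble groups
\[
H_0=1,\qquad H_k=\Z^r\wr H_{k-1}.
\]
The construction respects inclusions, and Magnus~\cite{magnus39} showed
that $F/[N,N]$ embeds in $\Z^r\wr(F/N)$ whenever $N$ is a normal subgroup
of a free group $F$ of rank $r$. Hence $H_k$ contains the free soluble
group of rank $r$ and derived length $k$. By Higman's
theorem~\cite{higman61} these groups lie in finitely presented groups, and
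the problem is whether the larger group can be chosen soluble.

Baumslag~\cite{baumslag73} and Remeslennikov~\cite{remeslennikov73} proved
that every finitely generated metabelian group embeds in a finitely
presented metabelian group (see~\cite{strebel13} for the history), and
Thomson~\cite{thomson77} proved the same with ``soluble linear'' in place
of ``metabelian''. This settles $k\leq2$. For $k\geq3$ the group $H_k$ is
not virtually nilpotent-by-nilpotent. Soluble linear groups do have this
property, as do the finitely presented groups of Abels~\cite{abels79},
Kharlampovich~\cite{kharlampovich81} and Robinson and Strebel~\cite{rs82},
and by Brookes, Roseblade and Wilson~\cite{brw97} so does every finitely
presented abelian-by-polycyclic group. None of these can contain $H_3$, and
recent strengthenings of Higman's theorem~\cite{openai26} do not preserve
solubility. As far as we know the problem has remained open both for
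$\Z\wr(\Z\wr\Z)$ and for the free soluble group of rank two and derived
length three. We solve it for all $r$ and $k$:

\begin{theorem}
\label{embed.th}
The group $H_k$ embeds in a finitely presented soluble group of derived
length at most $3k$. In particular, so does every finitely generated free
soluble group of derived length $k$.
\end{theorem}

Tuffley~\cite{tuffley04} proved that finite subset spaces are highly
connected by noting that a set of at most $k$ points avoids one of any
$k+1$ disjoint sets, so that the space is covered by simpler pieces. A
similar observation applies to the relations of a group: each relation we need avoids one of
four commuting subgroups, and conjugating by that subgroup produces an
infinite family of relations from one. Arguments with a spare index are
also familiar from presentations of Steinberg groups~\cite{km99} and of
Abels's group. We prove the theorem in section~\ref{proof.sec}, and
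section~\ref{discuss.sec} gives some consequences and describes what
remains open.

\subsection{Proof of Theorem~\ref{embed.th}}
\label{proof.sec}

We write $\conj{g}{x}=gxg^{-1}$ and $[g,x]=gxg^{-1}x^{-1}$. Call a pair
$(Q,W)$ \emph{admissible} if $W$ is an $\F_2Q$--module and $W^4\rtimes Q$
is finitely presented, where $Q$ acts diagonally on $W^4$. In that case $W$
is a finitely generated module, and $Q$ is finitely presented because it is
a retract of $W^4\rtimes Q$. An orbit is \emph{regular} if its points have
trivial stabilisers. Theorem~\ref{embed.th} follows by applying the next
lemma $k$ times, starting from $Q=H=1$ and $W=\F_2^r$.

\begin{lemma}
\label{step.lem}
Let $(Q,W)$ be admissible, with $Q$ soluble of derived length at most $d$,
and let $H\leq Q$ have at least $r$ regular orbits on $W$. Then there is an
admissible pair $(Q',W')$, with $Q'$ soluble of derived length at most
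$d+3$, such that $Q'$ contains a copy of $\Z^r\wr H$ having at least $r$
regular orbits on $W'$.
\end{lemma}

The new pair is built from locally constant functions on a profinite space.
We first describe the groups in which these functions take values, then
define $(Q',W')$, and then establish finite presentability one layer at a
time.

Put $z=t^2+t+1$ and $R_0=\F_2[t,1/(t(t+1)z)]$, and let $R$ be the ring
obtained by adjoining $2^n$th roots of all elements of $R_0$, for all $n$.
The $2^n$th roots of $t$, $t+1$ and $z$ generate a group of units
$T_0\cong\Zh^3$, which spans $R$ additively. Let $\tau$ be the squaring
automorphism of $R$, and put $T=T_0\rtimes\langle\tau\rangle$.

Let $\Phi=\Phi_1\times\Phi_2$ with $\Phi_i\cong\F_2^2$, and let
$\Lambda=\Lambda_1\times\Lambda_2$, where $\Lambda_i$ is the group of
functions $\Phi_i\to\Zh$ whose values sum to zero. Let $S$ be the group of
functions $\Phi\to R$. We refer to the copy of $R$ indexed by
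$\alpha=(\alpha_1,\alpha_2)\in\Phi$ as \emph{sheet} $\alpha$, and let
$(\lambda_1,\lambda_2)\in\Lambda$ act on this sheet as multiplication by
\[
t^{\lambda_1(\alpha_1)}(t+1)^{\lambda_2(\alpha_2)}.
\]
The group $\Phi$ acts on $\Lambda$ and $S$ by translation. The group $T$
acts on $S$ through its action on $R$, and on $\Lambda$ with $T_0$ acting
trivially and $\tau$ by doubling. Together these make $S$ a module for
$\Lambda\rtimes(\Phi\times T)$. As a $\Phi$--module $\Lambda$ is the direct
sum of the groups $A_\chi=\Zh\chi$, where $\chi$ runs over the six
non-trivial characters $\Phi\to\{\pm1\}$ that factor through $\Phi_1$ or
$\Phi_2$. Finally put $M=S^4$, so that each sheet of $M$ is a copy of
$R^4$, and let $D\cong R^4$ be the subgroup of $M$ fixed by $\Phi$.

In the following lemma $\Phi^2$ and $\Lambda^2$ act factor by factor, while
$T$ acts diagonally.

\begin{lemma}
\label{local.lem}
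\begin{enumerate}
\item[(a)] The groups $T$, $\Lambda^2\rtimes(\Phi^2\times T)$ and
$M^2\rtimes(\Lambda^2\rtimes T)$ are finitely presented.
\item[(b)] The projection of $M^2$ onto any one sheet of either factor is
the action of an element of $\Z[\Lambda^2\times T_0]$. Hence $M^2$ is
generated by the $\Lambda^2$--translates of the diagonal copy of $D$, and
$M$ by the $\Lambda$--translates of $D$.
\item[(c)] A biadditive map $c$ from $M\times M$ to an abelian group is
zero if it satisfies $c(\lambda m,\lambda m')=c(m,m')$ for all
$\lambda\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Ascending HNN extensions of finitely presented groups are finitely
presented. The first two groups in (a) are ascending HNN extensions, with
stable letter $\tau$, of finitely generated virtually abelian groups. For
the third we recall Baumslag's argument~\cite{baumslag73}. Consider the
group with generators $g,h,a_1,\ldots,a_N$ and relations
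\[
[g,h]=a_i^2=[a_i,a_j]=[a_i,\conj{g}{a_j}]=1,\qquad
\conj{h}{a_i}=a_i\,\conj{g}{a_i}.
\]
Suppose that $[a_i,\conj{g^l}{a_j}]=1$ for all $i,j$ and $0\leq l\leq n$,
where $n\geq1$. Conjugating the case $l=n$ by $h$ gives the case $l=n+1$.
The group is therefore the ascending HNN extension of $\F_2^N\wr\Z$ along
multiplication by $t+1$, which is $\F_2[t,1/(t(t+1))]^N\rtimes\Z^2$. An
ascending HNN extension along multiplication by $z$ gives
$R_0^N\rtimes\Z^3$. Taking $N=128$, extending by the finitely generated
group of integer valued elements of $\Lambda^2$, and forming the ascending
HNN extension along $\tau$, we obtain $M^2\rtimes(\Lambda^2\rtimes T)$.

Let $\alpha\neq\beta$ be sheets. They differ in some factor $\Phi_i$, and a
function in $\Lambda_i$ may be prescribed freely at two points. So some
$\lambda\in\Lambda$ acts trivially on sheet $\beta$, and on sheet $\alpha$
as a unit $\mu\in\{t,t+1\}$. Note that $\mu+1\in T_0$. The operator
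$(\mu+1)^{-1}(\lambda+1)$ is the identity on sheet $\alpha$ and zero on
sheet $\beta$, and if $\lambda$ is placed in one factor of $\Lambda^2$ then
it is zero on the other factor of $M^2$. The product of these operators
over all $\beta\neq\alpha$ is the projection required in (b). The remaining
assertions of (b) follow because $D$ is invariant under $T_0$.

For (c), the values of $c$ have order at most two. If $m$ and $m'$ lie in
distinct sheets $\alpha$ and $\beta$ then the element $\lambda$ above gives
$c((\mu+1)m,m')=0$, so $c$ vanishes on this pair of sheets. On a single
sheet, suitable elements of $\Lambda$ act as $t$ and as $t+1$, so
\[
c(tm,tm')=c(m,m')=c((t+1)m,(t+1)m').
\]
Expanding gives $c(tm,m')+c(m,tm')+c(m,m')=0$. Replacing $m$ by $tm$ we
find $c(zm,m')=0$, and $z$ is a unit.
\end{proof}

Now let $(Q,W)$ be admissible. Let $V$ be the direct sum of $W$ and a
vector space with basis $s_1,\ldots,s_4$ fixed by $Q$. Let
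$E=E_1\times\cdots\times E_4$ be a copy of $W^4$, with
$E_i=\{g_i(w)\mid w\in W\}$. We make $g_i(w)$ act on $V$ by sending $s_i$
to $s_i+w$ and fixing $W$ and the other $s_j$. Then the finitely presented
group $E\rtimes Q$ acts on $V$, and on the profinite space
$Y=\Hom(V,\F_2)$. Elements of $V$ are regarded as functions on $Y$, and
$L=\F_2\oplus V$ denotes the space of affine functions.

Choose a finite set $\Omega$ of non-zero generators of the module $W$, and
a basis of $W$ contained in $Q\Omega$. The elements of this basis, together
with the $s_i$, will be called \emph{coordinates}; they take their values
on $Y$ independently. Each coordinate is a $Q$--translate of an element of
the finite set $\Omega^+=\Omega\cup\{s_1,\ldots,s_4\}$.

Let $P$ be the abelian group of polynomial maps $Y\to\Phi$ of degree at
most two. It is spanned by the maps $\ell\ell'\phi$, with $\ell,\ell'\in L$
and $\phi\in\Phi$. Let $P_0$ be the finite subgroup of polynomials in the
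$s_i$ alone. Writing $C(Y,-)$ for locally constant functions, we define
\[
\Gamma=P\rtimes(E\rtimes Q),\qquad U=C(Y,\Lambda),\qquad
Q'=U\rtimes(\Gamma\times T),\qquad W'=C(Y,S).
\]
Here $E\rtimes Q$ acts on functions through its action on $Y$, and $P$, $U$
and $T$ act pointwise. Thus $W'$ is an $\F_2Q'$--module and
$(W')^4=C(Y,M)$. We identify $\Phi$, $\Lambda$ and $M$ with groups of
constant functions.

Two simple facts control the presentations of these groups. The first is
a pigeonhole argument resembling Tuffley's, and the second reduces the
number of coordinates.
\begin{enumerate}
\item
\label{spare.obs}
A collection of functions on $Y$ that together involve at most three of the
$s_i$ is fixed by some $E_j$. Moreover $P$ is generated by the conjugates
of $P_0$ under the product of any two of the $E_j$, as one sees by
expanding $(s_j+w)s_i$ and $(s_j+w)(s_l+w')$.
\item
\label{cut.obs}
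A locally constant function on $Y$ is a function of finitely many
coordinates. If $\omega$ is one of them, then on each of the halves
$\{\omega=0\}$ and $\{\omega=1\}$ it agrees with a function of the others.
\end{enumerate}

The next three proofs follow one pattern. To show that a group $G$ is
finitely presented we take the free product of finitely many finitely
presented subgroups of $G$, identify some finitely generated subgroups that
they share, and impose finitely many further relations that hold in $G$.
The result $\hat G$ is finitely presented and maps to $G$. The chosen
subgroups embed in $\hat G$, because they embed in $G$, and we keep their
names. We then prove that $\hat G\to G$ is an isomorphism.

\begin{lemma}
\label{poly.lem}
The group $\Gamma$ is finitely presented.
\end{lemma}

\begin{proof}
Let $\phi$ run over a basis of $\Phi$. The \emph{monomials} $\phi$,
$s_i\phi$ and $s_is_j\phi$, $i\neq j$, form a basis of $P_0$. Form $\hat G$
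from $E\rtimes Q$ and $P_0$ by requiring that $Q$ centralise $P_0$, that
$E_i$ centralise the monomials not involving $s_i$, and that
\begin{align*}
[g_i(\omega),s_is_j\phi]&=[g_l(\omega),s_ls_j\phi],\\
[g_i(\omega),s_i\phi]&=[g_j(\omega),[g_l(\omega),s_ls_j\phi]]
\end{align*}
for $\omega\in\Omega$ and distinct $i,j,l$. In $\Gamma$ both sides of the
first equation are $\omega s_j\phi$, and both sides of the second are
$\omega\phi$. Finitely many relations suffice, since $Q$ and $E_i\rtimes Q$
are finitely generated.

Fix $j$ and $\phi$, and put $\delta_i(w)=[g_i(w),s_is_j\phi]$ for
$i\neq j$. This element is centralised by $E_l$ for $l\neq i,j$, and
\[
\delta_i(w+w')=\conj{g_i(w)}{\delta_i(w')}\,\delta_i(w).
\]
The set of $w$ for which $\delta_i(w)$ is independent of $i$ contains
$Q\Omega$. If $w$ and $w'$ belong to it then $\delta_i(w')=\delta_l(w')$ is
centralised by $E_i$, so $w+w'$ belongs to it too. The set is therefore all
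of $W$. We denote the common value by $\{ws_j\phi\}$; it is additive in
$w$, and is centralised by $E_i$ for all $i\neq j$.

A monomial and $s_j$ together involve at most three indices. Computing
$\{ws_j\phi\}$ with an index $i$ that they miss shows that it commutes with
the monomial, so it commutes with $P_0$. Computing it with $i\neq j,l$ then
shows that it commutes with every $\{w's_l\phi'\}$.

Next put $\varepsilon_j(w,w')=[g_j(w'),\{ws_j\phi\}]$. For $i\neq j$,
conjugating the identity $\{w's_i\phi\}=[g_j(w'),s_is_j\phi]$ by $g_i(w)$
gives
\[
\varepsilon_i(w',w)\{w's_i\phi\}
 =[g_j(w'),\{ws_j\phi\}\,s_is_j\phi]
 =\varepsilon_j(w,w')\{w's_i\phi\}.
\]
Hence $\varepsilon_j(w,w')$ is symmetric in $w,w'$ and independent of $j$,
and we call it $\{ww'\phi\}$. It lies in
$\langle E_i,E_j,s_is_j\phi\rangle$ for every pair $i\neq j$. Given a
monomial or a group $E_l$ we can choose this pair to miss the indices
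involved, so $\{ww'\phi\}$ is central in $\langle E,P_0\rangle$. It follows
that it is additive in $w'$, and by symmetry in $w$. In particular it has
order at most two, and $\{ww\phi\}$ is additive in $w$. The equation
$[g_i(w),s_i\phi]=\{ww\phi\}$ holds for $w\in Q\Omega$, and by centrality
its solutions are closed under addition, so it holds for all $w$.

Since $w^2=w$ as a function on $Y$, we have
\[
P=P_0\oplus\bigoplus_\phi
\bigl(Ws_1\oplus\cdots\oplus Ws_4\oplus\Sym^2W\bigr)\phi .
\]
The elements found above therefore define a homomorphism $P\to\hat G$
lifting the inclusion $P\to\Gamma$. Its image contains $P_0$, and the
formulas above show that it is normalised by $E\rtimes Q$. So
$\hat G\to\Gamma$ is an isomorphism.
\end{proof}

For $\omega$ a coordinate or an element of $\Omega$, let
$U_\omega\cong\Lambda^2$ and $M_\omega\cong M^2$ be the subgroups of $U$
and $C(Y,M)$ consisting of the functions of $\omega$ alone. Let
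$P_\omega=\Phi+\omega\Phi\cong\Phi^2$ be the corresponding subgroup of $P$.

\begin{lemma}
\label{lamp.lem}
The group $Q'$ is finitely presented.
\end{lemma}

\begin{proof}
Form $\hat G$ from $\Gamma\times T$ and the groups
$U_\omega\rtimes(P_\omega\times T)$, $\omega\in\Omega^+$, identifying the
copies of each $P_\omega\times T$ and the copies of $\Lambda\rtimes T$.
For each of the six characters $\chi$ choose $\phi=\phi_\chi\in\Phi$ with
$\chi(\phi)=-1$, and let $P^\chi\leq P$ consist of the maps with values in
$\ker\chi$. We impose the following relations:
\begin{enumerate}
\item[(i)] $P^\chi\rtimes(E\rtimes Q)$ centralises $A_\chi$;
\item[(ii)] for $\omega\in\Omega^+$, $e\in\F_2$ and
$\ell\in\{1,s_1,\ldots,s_4\}$, the element $(\omega+e)\ell\phi$
centralises the subgroup of $U_\omega$ of $A_\chi$--valued functions
supported on $\{\omega=e\}$.
\end{enumerate}
In each case a finitely generated group commuting with $\tau$ is to
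centralise a copy of $\Zh$ generated by the $\tau$--conjugates of one
element, so finitely many relations suffice. By (i) the group $Q$
centralises $\Lambda$. Conjugating by an element of $Q$, chosen once for
each coordinate, we obtain a copy of $U_\omega$ in $\hat G$ for every
coordinate $\omega$. It contains $\Lambda$, is acted on by
$P_\omega\times T$ as in $Q'$, and satisfies (ii).

Fix $\chi$ and write $A=A_\chi$. For a scalar polynomial $f$ we abbreviate
$f\phi$ to $f$. Let $K$ be the subgroup of $\hat G$ generated by the groups
$\conj{\ell}{A}$, $\ell\in L$. Given a coordinate $\omega$, let $A_0$ and
$A_1$ be the two subgroups of $U_\omega$ in (ii). They commute, we have
\[
A\leq A_0A_1=\langle A,\conj{\omega}{A}\rangle,
\]
and $\omega$ centralises $A_0$ and inverts $A_1$. As in
observation~(\ref{spare.obs}), choose $j$ with $s_j\neq\omega$. Then $E_j$
centralises $A$ and $\omega$, and so centralises $A_e$. Conjugating the
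case $\ell=s_j$ of (ii) by $g_j(w)$ shows that $(\omega+e)w$ centralises
$A_e$ for all $w\in W$. Thus (ii) holds for all $\ell\in L$.

Let $K_e$ be generated by the groups $\conj{\ell}{A_e}$, $\ell\in L$. Since
$P$ is abelian, $\omega\ell$ centralises $K_0$ and acts on $K_1$ as $\ell$
does. The element $(\omega+1)\ell+\omega\ell'$ conjugates the commuting
pair $(A_0,A_1)$ to $(\conj{\ell}{A_0},\conj{\ell'}{A_1})$. Hence
\[
K=K_0K_1,\qquad [K_0,K_1]=1 .
\]
In particular $K$ is normalised by $\omega\ell$. As $\omega$ and $\ell$
vary these elements generate $P$ together with $L$ and $P^\chi$, and
$P^\chi$ centralises $K$. The groups $E\rtimes Q$ and $T$ permute the
groups $\conj{\ell}{A}$, so $K$ is normalised by $\Gamma\times T$.

We claim that $[a,\conj{\ell}{a}]=1$ for all $a\in A$ and $\ell\in L$. This
is clear when $\ell$ is constant, so it is enough to pass from $\ell$ to
$\ell+\omega$ for a coordinate $\omega$. Write $a=a_0a_1$ with
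$a_e\in A_e$. The claim for $\ell$ says that
\[
c=[a_1,\conj{\ell}{a_1}]=[a_0,\conj{\ell}{a_0}]^{-1}
\]
lies in $K_0\cap K_1$, which is central in $K$. The element $\omega\ell$
fixes $c$ because $c\in K_0$, and sends it to
$[\conj{\ell}{a_1},a_1]=c^{-1}$ because $c\in K_1$. So $c^2=1$, and
\[
[a,\conj{\ell+\omega}{a}]
=[a_0,\conj{\ell}{a_0}]\,[a_1,(\conj{\ell}{a_1})^{-1}]=c^{-2}=1,
\]
proving the claim. Since $A$ is locally cyclic, it follows that $K$ is
abelian.

Conjugation by $\tau$ is an automorphism of $K$ that squares each
generator, so $K$ is a $\Zh$--module. The constant $1\in L$ acts by
inversion, so $K$ is a cyclic module over the group ring $\Zh[V]$. The map
$v\mapsto(-1)^v$ identifies this ring with $C(Y,\Zh)$, and therefore $K$
maps isomorphically onto $C(Y,A_\chi)$.

Finally let $\chi\neq\chi'$, and choose $\psi\in\ker\chi'\setminus\ker\chi$
and $\psi'\in\ker\chi\setminus\ker\chi'$. By (i), the element
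$\ell\psi+\ell'\psi'$ conjugates the commuting pair $(A_\chi,A_{\chi'})$ to
$(\conj{\ell\phi_\chi}{A_\chi},\conj{\ell'\phi_{\chi'}}{A_{\chi'}})$. So
the six groups $K$ commute with each other. Their product is normalised by
$\Gamma\times T$, generates $\hat G$ together with it, and maps
isomorphically onto $U$. Hence $\hat G\to Q'$ is an isomorphism.
\end{proof}

\begin{lemma}
\label{module.lem}
The group $C(Y,M)\rtimes Q'$ is finitely presented.
\end{lemma}

\begin{proof}
For $e\in\F_2$ let $M_{\omega,e}$ be the subgroup of $M_\omega$ supported
on $\{\omega=e\}$, and let $D_{\omega,e}\leq M_{\omega,e}$ consist of the
functions with values in $D$. Form $\hat G$ from $Q'$ and the groups
$M_\omega\rtimes(U_\omega\rtimes T)$, $\omega\in\Omega^+$, identifying the
copies of each $U_\omega\rtimes T$ and the copies of
$M\rtimes(\Lambda\rtimes T)$. We require that $\Gamma$ centralise $D$, and
that $P_0$ centralise each $D_{\omega,e}$. Finitely many relations suffice,
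because $\Gamma$ and $P_0$ are finitely generated and commute with $T$,
while $D$ and $D_{\omega,e}$ are finitely generated $T$--modules.

The group $Q$ centralises $D$ and $\Lambda$, and so centralises $M$ by
Lemma~\ref{local.lem}(b). As before, conjugating by $Q$ gives a copy of
$M_\omega\rtimes(U_\omega\rtimes T)$ in $\hat G$ for every coordinate
$\omega$. It contains $M$, and $P_0$ centralises its subgroups
$D_{\omega,e}$. Let $K$ be generated by the $U$--conjugates of $D$. Then
$K$ is normalised by $Q'$ and contains every $M_\omega$, so $\hat G=KQ'$.
We must show that $K$ maps isomorphically onto $C(Y,M)$.

Fix a coordinate $\omega$. Each $E_j$ with $s_j\neq\omega$ centralises $D$
and $U_\omega$, and hence $M_\omega$. There are at least three such $j$, so
by observation~(\ref{spare.obs}) the whole of $P$ centralises
$D_{\omega,e}$. Write $U=U_0\times U_1$, where $U_e$ consists of the
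functions supported on $\{\omega=e\}$. Since the functions $(-1)^v$ span
$C(Y,\Zh)$, the group $U_{1-e}$ is generated by the $P$--conjugates of
$U_{1-e}\cap U_\omega$. The latter centralises $D_{\omega,e}$, and so
$U_{1-e}$ does too.

Let $K_{\omega,e}$ be generated by the $U$--conjugates of $D_{\omega,e}$.
It contains $M_{\omega,e}$ and is centralised by $U_{1-e}$. Using $U_0$ and
$U_1$ we can conjugate the commuting groups $D_{\omega,0}$ and
$D_{\omega,1}$ independently, so
\[
K=K_{\omega,0}K_{\omega,1},\qquad [K_{\omega,0},K_{\omega,1}]=1.
\]
The intersection of the two factors is central in $K$ and is centralised by
$U$.

We now show that $[M,\conj{u}{M}]=1$ for all $u\in U$, by induction on the
number of coordinates needed to express $u$. A constant $u$ normalises the
abelian group $M$. Otherwise, by observation~(\ref{cut.obs}) there are a
coordinate $\omega$ and functions $u_0,u_1\in U$ of fewer coordinates such
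that $u=u_e$ on $\{\omega=e\}$. Write each $m\in M$ as $m_0m_1$, with
$m_e\in M_{\omega,e}$. If $v$ is $u_0$ or $u_1$ then
$[m,\conj{v}{m'}]=1$ for all $m,m'\in M$, so
\[
c(m,m')=[m_0,\conj{v}{m_0'}]=[m_1,\conj{v}{m_1'}]^{-1}
\]
lies in $K_{\omega,0}\cap K_{\omega,1}$. Being central in $K$, it is
biadditive in $m$ and $m'$. Being centralised by $\Lambda$, which commutes
with $v$, it satisfies $c(\lambda m,\lambda m')=c(m,m')$. By
Lemma~\ref{local.lem}(c) it is trivial, and therefore
\[
[m,\conj{u}{m'}]=[m_0,\conj{u_0}{m_0'}]\,[m_1,\conj{u_1}{m_1'}]=1.
\]
This completes the induction, and shows that $K$ is abelian.

Regard $K$ as a module over the commutative ring $\Z[U\times T_0]$. By
Lemma~\ref{local.lem}(b), some element $\pi_{\omega,e}$ of this ring acts
on $M_\omega$ as the projection onto $M_{\omega,e}$. It then acts as the
identity on $K_{\omega,e}$ and as zero on $K_{\omega,1-e}$. Distinct
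coordinates $\omega_1,\ldots,\omega_n$ divide $Y$ into non-empty cells
\[
X=\{\omega_1=e_1,\ldots,\omega_n=e_n\},
\]
and the operators $\pi_X=\prod_i\pi_{\omega_i,e_i}$ sum to the identity on
$K$. Suppose that $u\in U$ is a function of these coordinates, with value
$\lambda$ on $X$. Then $u-\lambda$ is a sum of functions each supported on
some $\{\omega_i\neq e_i\}$, so $u$ acts on $\pi_XK$ as $\lambda$ does.
Every element of $K$ can therefore be written as $\sum_X\pi_Xm_X$ with
$m_X\in M$, for a suitable finite set of coordinates. The image of this sum
in $C(Y,M)$ is the function equal to $m_X$ on $X$. Hence $K\to C(Y,M)$ is
bijective.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{step.lem}]
The pair $(Q',W')$ is admissible by Lemma~\ref{module.lem}. The groups $E$,
$P$ and $U$ are abelian and $T$ is metabelian, so $Q'$ has derived length
at most $d+3$.

Let $w_1,\ldots,w_r$ represent distinct regular orbits of $H$ on $W$, and
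choose $\lambda\in\Lambda_1$ with $\lambda(0)=1$. The functions
$(-1)^{hw_i}$, for $h\in H$ and $1\leq i\leq r$, are distinct characters of
$Y$, and so are linearly independent. Hence $H$ and the functions
$(-1)^{w_i}\lambda\in U$ generate a copy of $\Z^r\wr H$ in $Q'$. Its
elements have the form $(b\lambda)h$, with $b\in C(Y,\Z)$ and $h\in H$.

Let $f_i\in W'$ take the value $z^i(t+1)^{w_1(y)}$ on every sheet over
$y\in Y$, where $w_1(y)$ is read as the integer $0$ or $1$. On sheet $0$
over $y$, the function $(b\lambda)h\cdot f_i$ takes the value
\[
t^{b(y)}z^i(t+1)^{(hw_1)(y)}.
\]
As $t$, $t+1$ and $z$ are multiplicatively independent, this function can
equal $f_j$ only if $i=j$, $b=0$ and $hw_1=w_1$, and the last condition
forces $h=1$. So $f_1,\ldots,f_r$ lie in distinct regular orbits.
\end{proof}

\subsection{Discussion}
\label{discuss.sec}

Theorem~\ref{embed.th} is the case of free soluble groups in the following
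soluble analogue of Higman's theorem.

\begin{conjecture}
Every finitely generated, recursively presented soluble group embeds in a
finitely presented soluble group.
\end{conjecture}

We have not proved this. To pass from a free soluble group to a quotient
one would have to impose a recursively enumerable set of relations by
finitely many relations in the larger group, and our construction does not
provide a way to do so. We also do not know the least possible derived
length in Theorem~\ref{embed.th}. The theorem does, however, rule out any
restriction on finitely presented soluble groups that passes to subgroups
and quotients and fails for some finitely generated soluble group.

\begin{theorem}
\label{section.th}
Every finitely generated soluble group is a quotient of a subgroup of a
finitely presented soluble group. For each $k$ there is a finitely
presented soluble group in which no subgroup of finite index has a normal
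series with fewer than $k$ nilpotent factors.
\end{theorem}

\begin{proof}
The first statement follows from Theorem~\ref{embed.th}, as a finitely
generated soluble group is a quotient of a free soluble group of finite
rank. For the second it suffices to treat subgroups $G$ of finite index in
$H_k$. This is clear for $k=1$. For $k\geq2$ write $H_k=B\rtimes H_{k-1}$,
and let $N$ be a nilpotent normal subgroup of $G$. If $h\in H_{k-1}$ is the
image of an element of $N$ then a power of $h-1$ annihilates the non-zero
group $B\cap G$. Now $H_{k-1}$ is torsion-free and $B$ is a free
$\Z\langle h\rangle$--module, so $h=1$. Thus $N\leq B$, and $G/N$ maps onto
a subgroup of finite index in $H_{k-1}$. The result follows by induction.
\end{proof}

The passage to a subgroup in Theorem~\ref{section.th} cannot be avoided.
Bieri and Strebel~\cite{bs80} showed that metabelian quotients of finitely
presented soluble groups are finitely presented, so that not even
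$\Z\wr\Z$ is such a quotient.

Our last example shows why the polynomial group $P$ was needed; compare
Cornulier's criterion~\cite{cornulier06} for a permutational wreath product
to be finitely presented. Let $Q=\Z^2$ act on $W=\F_2[t,1/(t(t+1))]$ as
multiplication by powers of $t$ and $t+1$. This pair is admissible by the
proof of Lemma~\ref{local.lem}. If we omit the $s_i$ and use only linear
functions to change signs, the analogue of $Q'$ is
\[
G=\Zh[W]\rtimes\bigl((W\rtimes Q)\times\langle\tau\rangle\bigr),
\]
where $\Zh[W]$ is the group ring and $\tau$ acts on it by doubling. Given a
finite union $\Delta$ of $Q$--orbits in $W$, define $G_\Delta$ by replacing
$\Zh[W]$ with the graph product of copies of $\Zh$ indexed by $W$, in which
the copies at $w$ and $w'$ commute when $w+w'\in\Delta$. The groups
$G_\Delta$ are finitely generated, the maps between them are surjective,
and their direct limit is $G$. Since $Q$ has infinitely many orbits on $W$,
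no map $G_\Delta\to G$ is injective, and so $G$ is not finitely presented.

\end{document}
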